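\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dE}{\mathbb E}
\newcommand{\dP}{\mathbb P}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\sH}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\title{Convergence to equilibrium and speed of the front\\ for the one-dimensional FA-1f model at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Fredrickson--Andersen one-spin facilitated model (FA-1f) on $\dZ$, for an arbitrary equilibrium density $q\in(0,1)$ of infected sites.

We show that it converges to equilibrium exponentially fast from every configuration that contains an infection. We also show that its front has a positive speed and satisfies a Donsker theorem. To our knowledge, such results were available only for large $q$.

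A free energy balance first shows that the front advances whatever lies behind it. We then control the memory of the process by a drift condition and erase it by a minorization, adapting a renewal scheme designed for the random walk on Gaussian Free Field percolation.
\end{abstract}

\section{Introduction}

\subsection{Context and motivation}
Kinetically constrained models were introduced to describe the slow relaxation of glasses, and FA-1f~\cite{FA} is one of the simplest. Each site is healthy or infected. At rate one, a site that has an infected neighbour forgets its state and becomes infected with probability $q$. The product measure of density $q$ is reversible and has a positive spectral gap for every $q$~\cite{CMRT}. Much less is known out of equilibrium, because the dynamics is not monotone and the all-healthy configuration is absorbing.

The basic conjecture is that, for every $q$, the process converges to equilibrium as soon as it starts with an infection; see the book~\cite{HT} and the discussion of open problems in~\cite{MST}. Blondel, Cancrini, Martinelli, Roberto and Toninelli~\cite{BCMRT} proved stretched exponential convergence for $q>1/2$, when the initial infections are not too sparse. Mountford and Valle~\cite{MV} obtained an exponential rate for $q$ close to $1$.

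A second problem is to describe the front, that is, the rightmost infection when a half-line is initially healthy. Blondel, Deshayes and Toninelli~\cite{BDT} proved a law of large numbers and a central limit theorem for $q$ above a threshold of about $0.76$, using a comparison with a supercritical contact process.

These restrictions on $q$ have a common origin. One must show that long healthy intervals tend to shrink, and for small $q$ the instantaneous drift of their endpoints can have the wrong sign. Yet small $q$ is the regime relevant to glasses. In this paper we solve both problems on $\dZ$ for all $q$.

\subsection{Setting}
Fix $q\in(0,1)$ and let $p:=1-q$. Fix also $\kappa:\{0,1\}^2\to[0,1]$ such that $\kappa(0,0)=0$ and
\[
\kappa_*:=\min\{\kappa(0,1),\kappa(1,0),\kappa(1,1)\}>0 .
\]

\subsubsection{The dynamics}
In a configuration $\eta\in\{0,1\}^{\dZ}$, the site $x$ is \textbf{infected} if $\eta(x)=1$ and \textbf{healthy} otherwise. Write $\kappa_x(\eta):=\kappa(\eta(x-1),\eta(x+1))$. Every site has a Poisson clock of rate $1$. Every ring carries a uniform mark $U\in[0,1]$ and a Bernoulli$(q)$ coin, and all these variables are independent. When $x$ rings and $U\le\kappa_x(\eta)$, the state of $x$ is replaced by the coin. This defines a Markov process $(\eta_t)$ with semigroup $(P_t)$. It is reversible for the product measure $\pi$ of density $q$. We use the letter $\pi$ for this measure on any set of sites.

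FA-1f is the case $\kappa(a,b)=\max(a,b)$. The choice $\kappa(a,b)=(a+b)/2$ gives the biased annihilating branching process~\cite{NS}, up to a time change.

\subsubsection{The process seen from the front}
Suppose that the rightmost infection of $\eta_0$ is at $0$. The \textbf{front} $X_t$ is the rightmost infection of $\eta_t$. Set $\omega_t(k):=\eta_t(X_t-k)$ for $k\ge1$. Then $(\omega_t)$ is a Markov process on $\Omega:=\{0,1\}^{\{1,2,\dots\}}$, whose semigroup we denote by $(Q_t)$. The front jumps by $+1$ at rate $\kappa(1,0)q$ and by $-1$ at rate $\kappa(1,0)p\,\omega_t(1)$. Hence
\begin{equation}\label{eq:mart}
X_t-\int_0^t f(\omega_s)\,ds\quad\text{is a martingale, where }f(\omega):=\kappa(1,0)\big(q-p\,\omega(1)\big).
\end{equation}

\subsection{Results}
Constants depend only on $q$ and $\kappa$.

\begin{theorem}[Exponential convergence]\label{thm:eq}
There exist $c,C>0$ such that the following holds for every $t\ge0$. If $\eta_0$ has an infection in $[-ct,ct]$, then the law of the restriction of $\eta_t$ to $[-ct,ct]$ is within $Ce^{-ct}$ of $\pi$ in total variation.
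\end{theorem}

In particular, local observables converge exponentially fast from every configuration other than the all-healthy one, and from every i.i.d.\ initial law of positive density.

\begin{theorem}[Strong LLN and Donsker theorem]\label{thm:front}
The process $(\omega_t)$ has a unique invariant law $\mu$. There exist $c,C,v,\sigma>0$ such that for every $\omega_0\in\Omega$:
\begin{enumerate}
\item[(a)] the law of $(\omega_t(k))_{1\le k\le t^{1/5}}$ is within $C\exp(-ct^{1/16})$ of the corresponding marginal of $\mu$ in total variation;
\item[(b)] $X_t/t\to v$ almost surely, and
\[
\Big(\frac{X_{nt}-vnt}{\sigma\sqrt n}\Big)_{0\le t\le1}\overset{(d)}{\longrightarrow}(B_t)_{0\le t\le1}
\]
in the Skorokhod topology as $n\to\infty$, where $B$ is a standard Brownian motion.
\end{enumerate}
Moreover $v\ge v_0:=\kappa_*q^3/(64\log(1/p))$.
\end{theorem}

\subsection{Proof strategy}
We follow the scheme used by Conchon-Kerjan~\cite{CK} for the random walk on level sets of the Gaussian Free Field on a regular tree. In that model a renewal does not erase the past, because the value of the field at the renewal point is remembered. The idea of~\cite{CK} is to prove escape estimates that are uniform in this memory, to deduce that the memory is driven towards small values (a drift condition), and to erase it with positive probability when it is small (a minorization). Here the memory is a whole configuration, and each step needs a new input.

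\medskip\noindent\textbf{I. Ballisticity.} The uniform escape estimate is the following.

\begin{proposition}\label{prop:ball}
We have $\displaystyle\liminf_{t\to\infty}\ \inf_{\omega\in\Omega}\ \dE_\omega[X_t]/t\ge v_0$.
\end{proposition}

The front can never be in detailed balance, so it dissipates free energy at a positive rate. In a stationary regime, the only source of free energy is the invasion of healthy sites. Hence the front must advance. To make this rigorous, we combine the entropy method of Holley and Stroock~\cite{HS} with stationarity in the frame of the front.

Let $d(\eta,y)$ be the distance from $y$ to the nearest infection of $\eta$, and let $d_t(y):=d(\eta_t,y)$. Proposition~\ref{prop:ball} yields a drift condition for this distance.

\begin{proposition}\label{prop:holes}
There exist $\theta\in(0,\log(1/p))$ and $\gamma,C>0$ such that for all $\eta\not\equiv0$, $y\in\dZ$ and $t\ge0$,
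\[
\dE_\eta\big[e^{2\theta d_t(y)}\big]^{1/2}\le C\big(1+e^{\theta d_0(y)-\gamma t}\big).
\]
\end{proposition}

\noindent\textbf{II. Loss of memory in the bulk.} A \textbf{hole} of length $\ell$ is a set of $\ell$ consecutive healthy sites. We show that an interval without long holes quickly reaches equilibrium, conditionally on everything outside it. Large holes near a site are measured by a drift function $W$. When $W$ is large it decreases, and when it is small a discrepancy at that site can be erased. This gives Theorem~\ref{thm:eq}.

\medskip\noindent\textbf{III. Renewal at the front.} Let $\cD_k$ be the set of laws on $\Omega$ under which $(\omega(i))_{i>k}$ has law $\pi$ and is independent of $(\omega(i))_{i\le k}$. The depth $k$ plays the role of the field value in~\cite{CK}. It can be halved at a small cost, and a bounded depth can be erased with positive probability. We obtain the following.

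\begin{proposition}\label{prop:renewal}
There exist $\alpha,c,C,C_1>0$ such that for every large enough power of two $k$, and all $\nu,\nu'\in\cD_k$, we have with $s:=5C_1k$,
\[
\dist(\nu Q_s,\cD_k)\le Ce^{-ck^{1/4}}\qquad\text{and}\qquad\|\nu Q_s-\nu'Q_s\|\le1-\alpha .
\]
\end{proposition}

Unlike in~\cite{CK}, this renewal concerns laws, and we do not construct renewal times along a trajectory. It is enough for Theorem~\ref{thm:front}.

\subsection{Open questions and related works}
\textbf{Related methods.} Controlling the distance to the nearest infection and then applying a logarithmic Sobolev inequality is the strategy of~\cite{BCMRT}. Repeated coupling attempts behind a front were used for the East model in~\cite{Blondel,GLM}, and for FA-1f in~\cite{BDT}. Our moving boundaries are a variant of the distinguished zero of Aldous and Diaconis~\cite{AD}. Step II combines Dobrushin's contraction method with the weighted form of Harris' theorem due to Hairer and Mattingly~\cite{HM}.

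\medskip\noindent\textbf{Branching and annihilation.} For the biased annihilating branching process, Sudbury~\cite{Sudbury} treated a range of parameters by a computer search for submartingales attached to the front. That process also has dualities, which are exploited in~\cite{MST}. We use neither tool.

\medskip\noindent\textbf{Cutoff and higher dimensions.} Ertul~\cite{Ertul} proved cutoff for FA-1f on an interval when $q$ is large. Theorem~\ref{thm:front} suggests that it holds for all $q$. Our free energy balance relies on intervals having two boundary sites, and we have no result on $\dZ^d$ for $d\ge2$.

\subsection{Plan of the paper}
Section~\ref{sec:relax} contains the estimates on propagation and relaxation. In Section~\ref{sec:ball} we prove Propositions~\ref{prop:ball} and~\ref{prop:holes}, and in Section~\ref{sec:eq} we prove Theorem~\ref{thm:eq}. Section~\ref{sec:renewal} establishes Proposition~\ref{prop:renewal}, from which we deduce Theorem~\ref{thm:front} in Section~\ref{sec:speed}.

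\subsection{Further definitions and conventions}
Intervals are intervals of $\dZ$. We write $\eta^x$ for $\eta$ flipped at $x$. We denote by $\|\cdot\|$ and $\dist$ the total variation distance, normalized to be at most $1$, and by $H(\rho|\pi)$ the relative entropy. To \textbf{resample} a set of sites is to give them new independent states of law $\pi$. The positive constants $c,C$ may change from line to line. We often use
\begin{equation}\label{eq:log}
(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2\qquad(a,b>0).
\end{equation}

\section{Propagation and relaxation}\label{sec:relax}

\subsection{Finite speed of propagation}
If $N$ is a Poisson variable of mean $t$, then
\begin{equation}\label{eq:poisson}
\dP(N\ge k)\le(et/k)^k\le e^{-k}\qquad\text{for }k\ge8t .
\end{equation}
Each of the following quantities is stochastically dominated by $N$.
\begin{itemize}
\item The number of jumps of the front during $[0,t]$.
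\item The increase $d_t(y)-d_0(y)$. Indeed, an infection can only heal when it has an infected neighbour. So $d_t(y)$ increases by unit steps, and only when the nearest infection is unique and rings.
\item The distance by which discrepancies penetrate a half-line where two configurations initially agree, when both use the same rings, marks and coins (the \textbf{basic coupling}). Indeed, they advance by one site only when that site rings.
\end{itemize}
It follows that $(P_t)$ and $(Q_t)$ are Feller semigroups.

\subsection{Relaxation in the absence of holes}
For a finite interval $J$ and a law $\rho$ on $\{0,1\}^J$, let
\[
\cE_J(\rho):=\sum_{x\in J}\sum_{\xi}\Big(\sqrt{q\rho(\xi)}-\sqrt{p\rho(\xi^x)}\Big)^2 ,
\]
where the inner sum is over those $\xi\in\{0,1\}^J$ in which $x$ is healthy and has an infected neighbour in $J$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:lsi}
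If $\ell\ge1$ and $|J|\ge2\ell$, then
\[
H(\rho|\pi)\le C\ell^3\cE_J(\rho)+C|J|\,\rho(J\text{ contains a hole of length }\ell).
\]
\end{lemma}

\begin{lemma}\label{lem:relax}
Let $\Delta,\ell,K\ge1$, and let $\eta_0$ have any law. Let $I$ be an interval determined by $\eta_0$, and let $I^+$ be the set of sites within distance $\lceil8\Delta\rceil$ of $I$. Assume that $|I|\ge2\ell$ and $|I^+|\le K$, and set
\[
\varepsilon:=\sup_{s\le\Delta}\dP(\eta_s\text{ has a hole of length $\ell$ in }I^+).
\]
Let $\rho$ be the law of $\eta_\Delta|_I$ given $\eta_0$ and $\eta_\Delta|_{I^c}$. Then
\[
\dE\|\rho-\pi\|\le CK^{1/2}\big(e^{-c\Delta/\ell^3}+\varepsilon+e^{-\Delta}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We define a shrinking \textbf{hidden interval} $J_s$, with $J_0=I^+$. Whenever one of the two outer neighbours of $J_s$ rings, we remove the adjacent endpoint from $J_s$. By~\eqref{eq:poisson},
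\begin{equation}\label{eq:shrink}
\dP(I\not\subset J_\Delta)\le2e^{-8\Delta}.
\end{equation}
Let $\cG_s$ be generated by $\eta_0$ and $(J_u,\eta_u|_{J_u^c})_{u\le s}$, and let $\rho_s$ be the law of $\eta_s|_{J_s}$ given $\cG_s$. Put $h(s):=\dE[H(\rho_s|\pi)]$, with $H=0$ if $J_s$ is empty. Then $h(0)\le CK$.

Between two removals, the outer neighbours of $J_s$ are frozen. The inside and the outside then evolve independently, so $\rho_s$ follows the forward equation of the dynamics in $J_s$ with a fixed boundary condition. This dynamics is reversible for $\pi$. By~\eqref{eq:log}, $H(\rho_s|\pi)$ decreases at rate at least $4\kappa_*\cE_{J_s}(\rho_s)$.

Removals are triggered by clocks outside $J_s$, so their times give no information on the inside. At a removal, $\rho_s$ is conditioned on the state of the removed site. By the chain rule, this does not increase the expected relative entropy.

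Thus $h$ is non-increasing. With $\varepsilon':=\varepsilon+2e^{-8\Delta}$, Lemma~\ref{lem:lsi} and~\eqref{eq:shrink} give, for $s<s'\le\Delta$,
\[
h(s)-h(s')\ge c\ell^{-3}\int_s^{s'}\big(h(u)-CK\varepsilon'\big)\,du .
\]
Taking $s'=s+\ell^3$, we get $h(s')-CK\varepsilon'\le(1+c)^{-1}(h(s)-CK\varepsilon')$. By iteration, $h(\Delta)\le CK(e^{-c\Delta/\ell^3}+\varepsilon')$.

On $\{I\subset J_\Delta\}$, condition further on $\eta_\Delta|_{J_\Delta\setminus I}$. By the chain rule, the resulting law of $\eta_\Delta|_I$ has expected relative entropy at most $H(\rho_\Delta|\pi)$. We conclude with Pinsker's inequality and~\eqref{eq:shrink}, since conditioning on less information decreases the expected distance to $\pi$.
\end{proof}

\begin{lemma}\label{lem:far}
Let $\omega_0$ have a law in $\cD_M$, and let $K\ge M+8t$. Resampling the sites of $(-\infty,-K)$ changes the law of $\eta_t$ by at most $e^{-8t}$.
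\end{lemma}

\begin{proof}
Use the hidden set $(-\infty,b_s)$, where $b_0=-M$ and $b_s$ decreases by one whenever the site $b_s$ rings. Initially the hidden states have law $\pi$, independently of the others. Their conditional law remains $\pi$, because $\pi$ is preserved both by the dynamics with a frozen boundary and by conditioning on one site. So the resampling has no effect on the law of $\eta_t$ restricted to $\{b_t\ge-K\}$. Now apply~\eqref{eq:poisson}.
\end{proof}

\section{Ballisticity}\label{sec:ball}

\subsection{Free energy}
For a law $\rho$ on binary words of length $\ell$, define
\[
F(\rho):=\sum_\xi\rho(\xi)\log\frac{\rho(\xi)}{m(\xi)},\qquad m(\xi):=(q/p)^{\#\{i:\ \xi(i)=1\}} .
\]
Since $\sum_\xi m(\xi)=p^{-\ell}$, we have
\begin{equation}\label{eq:Fbounds}
-\ell\log(1/p)\le F(\rho)\le\ell\log_+(p/q).
\end{equation}
For a random word $A$, let $F(A)$ be the free energy of its law. Let $F(A|Y)$ be the average free energy of its law given $Y$. Up to a term that is linear in $\rho$, $F$ is the opposite of the Shannon entropy $S$. Therefore
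\begin{equation}\label{eq:chain}
F(A,A')=F(A)+F(A'|A),\qquad F(A)\le F(A|Y)\le F(A)+S(Y).
\end{equation}
Adding deterministic healthy sites to a word does not change $F$.

The next bound expresses that a relaxed region has no free energy to give, however long it is.

\begin{lemma}\label{lem:relaxed}
For every $\ell$ there is $C(\ell)<\infty$ such that $F(\rho)\le\log_+(p/q)+1+C(\ell)\,\cE_J(\rho)$ whenever $|J|=\ell$.
\end{lemma}

\begin{proof}
Suppose that $\cE_J(\rho)=0$. Every non-zero word can be turned into the all-infected word by infecting neighbours of infections. Hence $\rho/m$ is constant on non-zero words. Evaluating it at a word with one infection shows that this constant is at most $p/q$. At the zero word, $\rho/m\le1$. So $F(\rho)\le\log_+(p/q)$. The lemma follows by compactness, as $F$ and $\cE_J$ are continuous.
\end{proof}

For two finite measures, let $\sH(\Gamma,\Gamma'):=\int(\sqrt{d\Gamma}-\sqrt{d\Gamma'})^2$ be the squared Hellinger distance. It does not increase when both measures are multiplied by the same $[0,1]$-valued function, or restricted to a smaller $\sigma$-field. Along an increasing sequence of $\sigma$-fields, it converges to its value on the $\sigma$-field they generate.

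\subsection{Proof of Proposition~\ref{prop:ball}}
Let $v_*$ be the $\liminf$ in the statement. Take times and starting points that realize it, and average the law of $\omega_s$ up to these times. By compactness, the Feller property and~\eqref{eq:mart}, a limit point is an invariant law under which $f$ has mean $v_*$. The minimum of this mean over invariant laws is attained at an ergodic one. It is therefore enough to prove that $\mu(f)\ge v_0$ for every ergodic invariant law $\mu$.

Fix such a $\mu$. Start with $X_0=0$ and $\omega_0\sim\mu$. By~\eqref{eq:mart} and the ergodic theorem, $X_T/T\to\mu(f)$ in $L^1$.

For $x\in\dZ$ and $t\ge0$, define two measures on the $\sigma$-field of the sites other than $x$:
\[
\Gamma^0_x(B):=q\,\dE\big[\kappa_x(\eta_t);\ \eta_t(x)=0,\ \eta_t\in B\big],\qquad
\Gamma^1_x(B):=p\,\dE\big[\kappa_x(\eta_t);\ \eta_t(x)=1,\ \eta_t\in B\big].
\]
Let $e_x(t):=\sH(\Gamma_x^0,\Gamma_x^1)\le1$, and define the \textbf{dissipation} $E(t):=\sum_xe_x(t)$.

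\medskip\noindent\textbf{Step 1: the front dissipates.} We claim that for every $t$,
\begin{equation}\label{eq:lower}
E(t)\ge\kappa_*q^3/256 .
\end{equation}
Let $u:=\mu(\omega(1)=1)$. Restricting both measures to the event that $x-1$ is infected and all sites to the right of $x$ are healthy gives
\[
e_x(t)\ge\kappa_*\Big(\sqrt{q\dP(X_t=x-1)}-\sqrt{p\dP(X_t=x,\ \omega_t(1)=1)}\Big)^2 .
\]
Restricting them instead to the event that the front is at $x+1$ gives
\[
e_x(t)\ge\kappa_*\Big(\sqrt{q\dP(X_t=x+1,\ \omega_t(1)=0)}-\sqrt{p\dP(X_t=x+1,\ \omega_t(1)=1)}\Big)^2 .
\]
Sum over $x$ and use $\sum(\sqrt{a_x}-\sqrt{b_x})^2\ge(\sqrt{\sum a_x}-\sqrt{\sum b_x})^2$. We get $E(t)\ge\kappa_*\max(a^2,b^2)$, where
\[
a:=\sqrt q-\sqrt{pu},\qquad b:=\sqrt{q(1-u)}-\sqrt{pu}.
\]
If $u<q/4$, then $a\ge\sqrt q/2$. Otherwise $a-b\ge\sqrt q\,u/2\ge q^{3/2}/8$. In both cases $\max(|a|,|b|)\ge q^{3/2}/16$, which proves~\eqref{eq:lower}.

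\medskip\noindent\textbf{Step 2: balance in a fixed window.} This is the computation of~\cite{HS}. Let $A_n(t):=\eta_t|_{[-n,n]}$. Let $e^n_x(t)$ be defined like $e_x(t)$, using only the sites of $[-n,n]\setminus\{x\}$. Then $e^n_x\uparrow e_x$ as $n\to\infty$. We claim that for $t>0$,
\begin{equation}\label{eq:HS}
\frac{d}{dt}F(A_n(t))\le-4\sum_{|x|<n}e_x^n(t)+2\sqrt{e_n(t)}+2\sqrt{e_{-n}(t)} .
\end{equation}
Let $\rho$ be the law of $A_n(t)$ and $g:=\rho/m$. This law has full support: one can infect all of $[-n,n+1]$ and then set the states from left to right. Let $r_x(\xi)$ be $q$ if $\xi(x)=0$ and $p$ otherwise, so that $r_x(\xi)m(\xi)=r_x(\xi^x)m(\xi^x)$. Let $\Gamma_x(\xi):=r_x(\xi)\dE[\kappa_x(\eta_t);A_n(t)=\xi]$. By the forward equation, the derivative in~\eqref{eq:HS} is the sum over $|x|\le n$ and over unordered pairs $\{\xi,\xi^x\}$ of
\begin{equation}\label{eq:pair}
\big(\Gamma_x(\xi)-\Gamma_x(\xi^x)\big)\log\frac{g(\xi^x)}{g(\xi)} .
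\end{equation}
If $|x|<n$, then $\kappa_x$ is determined by $\xi$. So either both fluxes vanish, or $\Gamma_x(\xi^x)/\Gamma_x(\xi)=g(\xi^x)/g(\xi)$. By~\eqref{eq:log}, the site $x$ contributes at most $-4e_x^n$.

If $|x|=n$, label the pair so that $\Gamma_x(\xi)\ge\Gamma_x(\xi^x)$. We have $\log z\le\sqrt z$, and
\[
\Gamma_x(\xi)\frac{g(\xi^x)}{g(\xi)}\le r_x(\xi)m(\xi)g(\xi^x)=r_x(\xi^x)\rho(\xi^x)\le\rho(\xi^x).
\]
Hence~\eqref{eq:pair} is at most $2\big(\sqrt{\Gamma_x(\xi)}-\sqrt{\Gamma_x(\xi^x)}\big)\sqrt{\rho(\xi^x)}$. By the Cauchy--Schwarz inequality, the site $x$ contributes at most $2\sqrt{e^n_x}\le2\sqrt{e_x}$. This proves~\eqref{eq:HS}.

\medskip\noindent\textbf{Step 3: the available free energy.} Fix $T>0$, and let $B_n:=(\eta_T(X_T-n),\dots,\eta_T(X_T))$. By stationarity, $F(A_n(0))=F(B_n)$. By~\eqref{eq:chain},
\begin{equation}\label{eq:avail}
F(A_n(0))-F(A_n(T))\le S(X_T)+\sum_x\dP(X_T=x)\,\Phi_n(x),
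\end{equation}
where $\Phi_n(x)$ is the value of $F(B_n)-F(A_n(T))$ under $\dP(\,\cdot\,|X_T=x)$. Under this conditioning, when $|x|\le n$, the word $B_n$ records the sites of $[x-n,x]$. The word $A_n(T)$ records those of $[-n,x]$, followed by healthy sites. By~\eqref{eq:Fbounds} and~\eqref{eq:chain}, we obtain three facts.
\begin{itemize}
\item If $0\le x\le n$, then $\Phi_n(x)\le x\log(1/p)$.
\item If $-n\le x<0$, let $J:=[x-n,-n-1]$, and let $\rho_n$ be the law of $\eta_T|_J$ given $\eta_T|_{[-n,\infty)}$. Then $\Phi_n(x)=\dE[F(\rho_n)\,|\,X_T=x]$.
\item For all $n\ge1$ and $x$, we have $|\Phi_n(x)|\le C|x|$. When $|x|>n$, this is because both free energies are $O(n)$.
\end{itemize}
Since $\dE|X_T|\le T$, we have $S(X_T)\le C\log(2+T)$. The third fact thus bounds~\eqref{eq:avail} uniformly in $n$. Integrating~\eqref{eq:HS} and letting $n\to\infty$ shows that $\int_0^TE(t)\,dt<\infty$.

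This has two consequences. First, the integrals of the boundary terms in~\eqref{eq:HS} tend to $0$, so that
\begin{equation}\label{eq:balance}
4\int_0^TE(t)\,dt\le\limsup_{n\to\infty}\big(F(A_n(0))-F(A_n(T))\big).
\end{equation}
Second, $E(T)<\infty$ for almost every $T$. Take such a $T$, and fix $x<0$. For $y\in J$, restrict $\Gamma_y^0$ and $\Gamma_y^1$ to the event that $y$ has an infected neighbour in $J$, and then to the sites of $[x-n,\infty)$. This gives
\[
\kappa_*\,\dE[\cE_J(\rho_n)]\le\sum_{y\in J}e_y(T)\underset{n\to\infty}{\longrightarrow}0 .
\]
As $|J|=|x|$ is fixed, Lemma~\ref{lem:relaxed} shows that $\limsup_n\Phi_n(x)\le\log_+(p/q)+1$ whenever $\dP(X_T=x)>0$.

\medskip\noindent\textbf{Conclusion.} Combine~\eqref{eq:lower}, \eqref{eq:avail} and~\eqref{eq:balance}, using the domination $|\Phi_n(x)|\le C|x|$ to pass to the limit. For almost every $T$,
\[
\frac{\kappa_*q^3}{64}\,T\le\log(1/p)\,\dE[\max(X_T,0)]+C\log(2+T).
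\]
Dividing by $T$ and letting $T\to\infty$ gives $\max(\mu(f),0)\ge v_0$, hence $\mu(f)\ge v_0$. \qed

\subsection{Proof of Proposition~\ref{prop:holes}}
By Proposition~\ref{prop:ball}, we can fix $T$ such that $\dE_\omega[X_T]\ge1$ for all $\omega$, both in our model and in its mirror image. Since $|X_T|$ is dominated by a Poisson variable, for small $\theta\in(0,\log(1/p))$ we have in both models
\begin{equation}\label{eq:expfront}
\sup_\omega\dE_\omega\big[e^{-2\theta X_T}\big]\le1-\theta .
\end{equation}

We may take $y=0$. Let $D:=d_0(0)$, and assume by symmetry that $-D$ is infected. Let $\eta'$ be obtained from $\eta$ by healing all sites to the right of $-D$, and let $X'$ be its front. The two configurations agree to the left of $D$. Under the basic coupling, with probability $1-o(1)$ as $D\to\infty$, they agree on $(-\infty,0]$ at time $T$ and $X'_T\le0$. On this event, $d_T(0)-D\le-(X'_T-X'_0)$. In any case, $d_T(0)-D$ is dominated by a Poisson variable of mean $T$.

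By~\eqref{eq:expfront} and the Cauchy--Schwarz inequality, $\dE_\eta[e^{2\theta(d_T(0)-D)}]\le1-\theta/2$ for $D$ large enough, uniformly in $\eta$. Hence, for all $\eta\not\equiv0$,
\[
\dE_\eta\big[e^{2\theta d_T(0)}\big]\le(1-\theta/2)\,e^{2\theta d_0(0)}+C .
\]
We iterate this bound at multiples of $T$. The remaining time costs a constant factor. \qed

\section{Convergence to equilibrium}\label{sec:eq}
Let $\theta':=\min(\gamma,1)/100$. Our drift function is
\[
W_x(\eta):=\sum_{z\in\dZ}e^{\theta d(\eta,z)-\theta'|z-x|}\in[1,\infty].
\]
It is non-increasing in $\eta$, and $W_y\le e^{\theta'|y-x|}W_x$. Proposition~\ref{prop:holes} and Minkowski's inequality give
\begin{equation}\label{eq:W}
\dE_\eta\big[W_y(\eta_t)^2\big]^{1/2}\le C\big(1+e^{\theta'|y|-\gamma t}\,W_0(\eta)\big).
\end{equation}
For a continuous function $g$ on $\{0,1\}^\dZ$, set
\[
\delta_x(g):=\sup\Big\{\frac{|g(\eta^x)-g(\eta)|}{W_x(\eta)}:\ \eta(x)=0,\ W_x(\eta)<\infty\Big\},\qquad\delta(g):=\sum_x\delta_x(g).
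\]
Let $\zeta,\zeta'$ be configurations with finite $W_0$. Going from each of them to $\max(\zeta,\zeta')$ by infecting one site at a time, we get
\begin{equation}\label{eq:path}
|g(\zeta)-g(\zeta')|\le\sum_y\delta_y(g)\,\one_{\{\zeta(y)\ne\zeta'(y)\}}\big(W_y(\zeta)+W_y(\zeta')\big).
\end{equation}

\begin{lemma}\label{lem:contract}
There exists $T$ such that $\delta(P_Tg)\le\delta(g)/2$ for every continuous $g$.
\end{lemma}

\begin{proof}
Let $T$ be a large integer and $I:=[-8T,8T]$. Take $\eta$ with $\eta(0)=0$ and $w:=W_0(\eta)<\infty$. Let $\eta'$ be $\eta$ with the origin infected. We construct a coupling $(\zeta,\zeta')$ of the laws at time $T$ started from $\eta$ and $\eta'$, such that
\begin{equation}\label{eq:K}
\dE\big[\one_{\{\zeta(y)\ne\zeta'(y)\}}(W_y(\zeta)+W_y(\zeta'))\big]\le K(y)\,w,\qquad K(y):=\begin{cases}CT^{-2}&\text{if }y\in I,\\ Ce^{-|y|/4}&\text{if }y\notin I.\end{cases}
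\end{equation}
This is enough. Indeed, \eqref{eq:path} and translation invariance then give $\delta_x(P_Tg)\le\sum_yK(y-x)\delta_y(g)$, and $\sum_yK(y)\le1/2$ for $T$ large.

By~\eqref{eq:W} and the Cauchy--Schwarz inequality, the expectation in~\eqref{eq:K} is at most
\begin{equation}\label{eq:CS}
C\,\dP(\zeta(y)\ne\zeta'(y))^{1/2}\big(1+e^{\theta'|y|-\gamma T}w\big).
\end{equation}
Outside $I$, we always use the basic coupling. Then $\dP(\zeta(y)\ne\zeta'(y))\le e^{-|y|}$ by~\eqref{eq:poisson}, and~\eqref{eq:K} holds for $y\notin I$. Inside $I$, we distinguish two cases.

\medskip\noindent\textbf{Drift: $w\ge T^2$.} We keep the basic coupling. For $y\in I$, \eqref{eq:CS} is at most $C(T^{-2}+e^{-\gamma T/2})w$, as required.

\medskip\noindent\textbf{Coupling: $w<T^2$.} For $|z|\le13T$, we have $e^{\theta d(\eta,z)}\le T^2e^{13\theta'T}\le e^{\gamma T/2}$, and likewise for $\eta'$. By Proposition~\ref{prop:holes}, $\dE[e^{\theta d_s(z)}]\le C$ for such $z$ and all $s\in[T/2,T]$, in both processes. A hole of length $\ell$ contains a site at distance at least $\ell/2$ from all infections. So at each such time, $[-13T,13T]$ contains a hole of length $\ell$ with probability at most $CTe^{-\theta\ell/2}$.

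Apply Lemma~\ref{lem:relax} from time $T/2$, with $\Delta=T/2$ and $\ell=\lceil T^{1/4}\rceil$. The law of $\zeta|_I$ given $\zeta|_{I^c}$ is at expected distance at most $Ce^{-cT^{1/4}}$ from $\pi$, and the same holds for $\zeta'$. Given the two outer configurations, we draw the inner ones from an optimal coupling of these two conditional laws. Both marginals are correct, and $\dP(\zeta|_I\ne\zeta'|_I)\le Ce^{-cT^{1/4}}$. With~\eqref{eq:CS}, this gives~\eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
Let $R:=\lfloor at\rfloor$, where $a:=\min(1,\gamma/(6\theta))$, and suppose that $\eta_0$ has an infection in $[-R,R]$. With $T$ as in Lemma~\ref{lem:contract}, let $n:=\lfloor R/(8T)\rfloor$ and $s:=nT$. For $|z|\le2R$, we have $\theta d_0(z)\le3\theta R\le\gamma(t-s)$. Hence $\dE[e^{\theta d_{t-s}(z)}]\le C$ by Proposition~\ref{prop:holes}.

Let $\zeta$ be obtained from $\eta_{t-s}$ by infecting all sites outside $[-2R,2R]$. Then $\sup_y\dE[W_y(\zeta)]\le C$. The same bound holds for $\zeta'\sim\pi$, because $\theta<\log(1/p)$.

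Let $g$ be the indicator of an event that depends only on $[-R,R]$, so that $\delta(g)\le2R+1$. By finite speed of propagation, $|\dE[g(\eta_t)]-\dE[P_sg(\zeta)]|\le2e^{-R}$. By~\eqref{eq:path} and Lemma~\ref{lem:contract},
\[
\big|\dE[P_sg(\zeta)]-\pi(g)\big|=\big|\dE[P_sg(\zeta)-P_sg(\zeta')]\big|\le C\delta(P_sg)\le C(2R+1)2^{-n}.
\]
The theorem follows for $c$ small enough.
\end{proof}

\section{Renewal}\label{sec:renewal}
In this section we prove Proposition~\ref{prop:renewal}. For a word $\xi$ of length $M$, let $\nu_\xi\in\cD_M$ be the law under which $\omega$ begins with $\xi$ and continues according to $\pi$. Every element of $\cD_M$ is a mixture of such laws.

The front moves by unit steps. Applying Proposition~\ref{prop:holes} at the time when it first reaches a site $y\ge1$, we get for every initial condition and all $r,s\ge0$,
\begin{equation}\label{eq:visited}
\dP\Big(\max_{u\le s}X_u\ge y,\ d_s(y)\ge r\Big)\le Ce^{-\theta r}.
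\end{equation}
Let $C_1:=\max(1,\theta/\gamma)$. The next lemma is the drift condition for the depth.

\begin{lemma}\label{lem:depth}
There exist $c,C>0$ such that the following holds for every large enough integer $j$. Let $\xi$ be a word of length $M\le j^5$ with no hole longer than $D$, and let $C_1(D+j)\le t\le j^5$. Then
\[
\dist(\nu_\xi Q_t,\cD_j)\le\varepsilon_j:=Ce^{-cj^{1/4}} .
\]
\end{lemma}

\begin{proof}
Let $\Delta:=j/20$, $\ell:=\lceil j^{1/4}\rceil$ and $K:=M+\lceil16t\rceil$. The event $G:=\{|X_{t-\Delta}|\le8t\}$ has probability at least $1-e^{-8t}$. On $G$, let
\[
b:=X_{t-\Delta}-\lceil8\Delta\rceil-1,\qquad I:=[-K,b].
\]
Then $|I|\ge2\ell$. The enlarged interval $I^+$ lies to the left of $X_{t-\Delta}$, inside a deterministic interval of length $Cj^5$.

We first exclude holes in $I^+$ at a time $s\in[t-\Delta,t]$. For $y\le0$, we have $\dE[e^{\theta d_0(y)}]\le Ce^{\theta D}$: either $d_0(y)\le D$, or $y<-M$ and $d_0(y)$ is dominated by a geometric variable. Since $\gamma s\ge\theta D$, Proposition~\ref{prop:holes} gives $\dP(d_s(y)\ge\ell/2)\le Ce^{-\theta\ell/2}$. The positive sites of $I^+$ have been visited by the front, so~\eqref{eq:visited} applies to them. By a union bound, given $G$, the interval $I^+$ contains a hole of length $\ell$ at time $s$ with probability at most $Cj^5e^{-\theta\ell/2}$.

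We can now apply Lemma~\ref{lem:relax} from time $t-\Delta$, conditionally on $G$. It shows that resampling $I$ on $G$ changes the law of $\eta_t$ by at most $Ce^{-cj^{1/4}}$. By Lemma~\ref{lem:far}, resampling $(-\infty,-K)$ changes it by at most $e^{-8t}$. Markov kernels contract total variation, so performing the two operations in succession changes it by at most the sum of these errors.

Finally, the event $G\cap\{b<X_t\le b+j\}$ has probability at least $1-Ce^{-cj}$ by~\eqref{eq:poisson}. It is determined by $\eta_{t-\Delta}$ and by the states to the right of $b$ at time $t$. On this event, the resampling leaves the front in place and renews every site at distance more than $j$ behind it. Conditionally on this event, the resampled configuration seen from the front thus has a law in $\cD_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:renewal}]
The first bound is Lemma~\ref{lem:depth} with $M=D=j=k$, together with the convexity of $\cD_k$. We prove the second one in two steps.

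\medskip\noindent\textbf{Step 1: reaching a bounded depth.} Fix a power of two $L$ large enough that Lemma~\ref{lem:depth} applies for all $j\ge L$, that $4C_1\le L^4$, and that $\sum_{i\ge0}\varepsilon_{2^iL}\le1/4$. For $j\ge L$, the lemma with $M=D=2j$ shows that $Q_{4C_1j}$ maps $\cD_{2j}$ to within $\varepsilon_j$ of $\cD_j$.

Apply this successively with $j=k/2,k/4,\dots,L$. After a deterministic time at most $4C_1k$, the laws started from $\nu$ and $\nu'$ are both within $1/4$ of $\cD_L$. We can then couple the two configurations so that they agree at all depths greater than $L$ with probability at least $1/2$.

\medskip\noindent\textbf{Step 2: minorization.} Translate both fronts to $0$, and run the basic coupling for one unit of time. Consider the event that:
\begin{itemize}
\item the sites $1$, $0$ and $-L-1$ do not ring;
\item the sites $-1,\dots,-L$ ring exactly once each, in this order, with marks at most $\kappa_*$ and coins equal to $1$.
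\end{itemize}
This event is independent of the configurations. Call its probability $2\alpha>0$. On it, both fronts stay at $0$ and all of $[-L,0]$ ends up infected. The frozen site $-L-1$ shields the sites to its left, so agreement on $(-\infty,-L-1]$ is preserved. The two configurations therefore coincide with probability at least $\alpha$. The total time used is at most $4C_1k+1\le s$, which concludes the proof.
\end{proof}

\section{Existence of the speed}\label{sec:speed}

\subsection{Proof of Theorem~\ref{thm:front}(a)}
\textbf{Iterating the renewal.} Let $k$ and $s=5C_1k$ be as in Proposition~\ref{prop:renewal}, and set
\[
a_n:=\sup_{\nu,\nu'\in\cD_k}\|\nu Q_{ns}-\nu'Q_{ns}\| .
\]
Given $\nu,\nu'\in\cD_k$, choose $\nu_1,\nu_1'\in\cD_k$ within $2\varepsilon_k$ of $\nu Q_s$ and $\nu'Q_s$ respectively. Then $\|\nu_1-\nu'_1\|\le1-\alpha+4\varepsilon_k$. Splitting the difference of their first $k$ coordinates into positive and negative parts, we can write $\nu_1-\nu_1'=\|\nu_1-\nu_1'\|(\nu_2-\nu_2')$ with $\nu_2,\nu_2'\in\cD_k$. Hence $a_{n+1}\le4\varepsilon_k+(1-\alpha+4\varepsilon_k)a_n$. For $k$ large, this gives
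\begin{equation}\label{eq:an}
a_n\le(1-\alpha/2)^n+8\varepsilon_k/\alpha .
\end{equation}

\noindent\textbf{Arbitrary initial conditions.} Let $t$ be large, and let $k$ be the largest power of two not exceeding $t^{1/4}$. Put $M:=k^3$ and $t':=t-k^2$. By iterating~\eqref{eq:expfront}, and by~\eqref{eq:poisson}, we have $M<X_{t'}\le8t$ with probability at least $1-Ce^{-ct}$. On this event, the front has visited each of the $M$ sites behind it. By~\eqref{eq:visited}, the word $(\omega_{t'}(i))_{i\le M}$ has no hole of length $k$, except with probability $Ce^{-ck}$.

At time $t'$, resample all sites at depth greater than $M$. During the remaining time $k^2$, neither the discrepancies nor the front travel further than $8k^2$, except with probability $Ce^{-k^2}$. As $M-16k^2\ge k$, the resampling changes the law of $(\omega_t(i))_{i\le k}$ by at most $Ce^{-k^2}$.

By Lemma~\ref{lem:depth} with $D=j=k$, the law of the modified process at time $t'+2C_1k$ is within $Ce^{-ck^{1/4}}$ of $\cD_k$. There remains enough time to apply~\eqref{eq:an} with $n\ge ck$. So for any two initial conditions, the laws of $(\omega_t(i))_{i\le k}$ are within $Ce^{-ck^{1/4}}\le C\exp(-ct^{1/16})$ of each other.

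An invariant law $\mu$ exists by compactness and the Feller property. Averaging one of the two initial conditions over $\mu$ proves (a), since $k\ge t^{1/5}$. It also shows that $\mu$ is the only invariant law, even for the kernel $Q_1$. \qed

\subsection{Proof of Theorem~\ref{thm:front}(b)}
Let $v:=\mu(f)$. By (a) and~\eqref{eq:mart}, $\dE_\omega[X_t]/t\to v$, so $v\ge v_0$ by Proposition~\ref{prop:ball}. By (a) again,
\[
\chi(\omega):=\int_0^\infty\big(Q_tf(\omega)-v\big)\,dt
\]
converges uniformly, and defines a bounded continuous function. By~\eqref{eq:mart},
\[
Z_n:=X_n-vn+\chi(\omega_n)-\chi(\omega_0)
\]
is a martingale, whose increments have uniformly bounded moments of all orders. In particular $Z_n/n\to0$ almost surely.

The conditional variance of $Z_{n+1}-Z_n$ is $V(\omega_n)$, where $V(\omega):=\dE_\omega[Z_1^2]$. This function is continuous by finite speed of propagation. Breiman's theorem~\cite{Breiman} states that for a Feller chain on a compact metric space with a unique invariant law, ergodic averages of continuous functions converge almost surely to their stationary mean, from every starting point. Thus
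\[
\frac1n\sum_{i<n}V(\omega_i)\longrightarrow\sigma^2:=\mu(V)\quad\text{almost surely}.
\]
Together with the moment bound, this is the hypothesis of the martingale invariance principle~\cite[Theorem~7.1.4]{EK}. So $(Z_{\lfloor nt\rfloor}/\sqrt n)_{t\le1}$ converges in law to $\sigma B$. Since $\chi$ is bounded and the displacements of $X$ in unit time have uniform Poisson tails, both limit theorems pass from $Z$ to $X$.

\medskip\noindent\textbf{Positivity of $\sigma$.} If $\sigma=0$, then $Z_1=0$ almost surely when $\omega_0\sim\mu$, so that $|X_1-v|\le2\sup|\chi|$. But the front advances by any prescribed distance in unit time with positive probability. Hence $\sigma>0$. \qed

\appendix
\section{Appendix: proof of Lemma~\ref{lem:lsi}}
Let $g:=\sqrt{\rho/\pi}$. Call a flip \textbf{legal} if the flipped site has an infected neighbour in $J$. Since $q\pi(\xi)=p\pi(\xi^x)$ when $\xi(x)=0$, the quantity $\cE_J(\rho)$ is, up to constants, the sum of $\pi(\xi)(g(\xi)-g(\xi^x))^2$ over legal flips. The product measure $\pi$ satisfies the logarithmic Sobolev inequality
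\begin{equation}\label{eq:gross}
H(\rho|\pi)\le C\sum_{x\in J}\sum_\xi\pi(\xi)\big(g(\xi)-g(\xi^x)\big)^2,
\end{equation}
with $C$ depending only on $q$~\cite[Theorem~A.2 and Lemma~3.2]{DSC}.

As $|J|\ge2\ell$, every $x\in J$ has $\ell$ consecutive sites of $J$ immediately on one side. Call this set $J_x$. For fixed $x$, the terms of~\eqref{eq:gross} in which $J_x$ is healthy add up to at most $C\rho(J_x\text{ is healthy})$, because $(a-b)^2\le a^2+b^2$ for $a,b\ge0$. This gives the second term of the lemma.

In the other terms, let $y$ be the infection of $J_x$ closest to $x$. Move it towards $x$ by repeatedly infecting the next site and healing the previous one, until it is adjacent to $x$. Flip $x$, then undo the moves in reverse order. This is a path of at most $4\ell$ legal flips from $\xi$ to $\xi^x$. Along it, the number of infections differs from that of $\xi$ by at most $2$, so $\pi$ varies by a bounded factor.

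A given legal flip is used at most $C\ell^2$ times by these paths. Indeed, $x$ and $y$ lie within distance $\ell$ of the flipped site. Once they are chosen, $\xi$ is determined up to its value at $x$, since $\xi(y)=1$ and $\xi$ is healthy between $x$ and $y$. By the Cauchy--Schwarz inequality along each path, these terms add up to at most $C\ell^3\cE_J(\rho)$. \qed

\end{document}
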